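\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{claim1}{Claim 1}
\newtheorem*{claim2}{Claim 2}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Hull}{\operatorname{Hull}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\bs}{\backslash}

\begin{document}

\title[The Gromov--Lawson--Thurston conjecture]{Virtually symplectic fillings and the Gromov--Lawson--Thurston conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Gromov, Lawson and Thurston that a plane bundle over a closed surface of genus $g\geq 2$ can carry a complete hyperbolic metric only if its Euler number satisfies $|e|\leq 2g-2$. No geometric finiteness is assumed. More generally, every $\pi_1$-injective surface in a complete hyperbolic $4$-manifold obeys the bound on its self-intersection that a symplectic finite cover would impose.
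\end{abstract}

\maketitle

\section*{Introduction}

For a compact surface $S$, let $\chi_-(S)$ be the sum of $\max\{0,-\chi\}$ over its components. Consider two questions about a $4$-manifold $X$:
\begin{enumerate}
\item[\textbf{Q1:}] Does $X$ have a symplectic finite cover?
\item[\textbf{Q2:}] Does every closed surface $S\subset X$ satisfy $S\cdot S\leq\chi_-(S)$?
\end{enumerate}
Both sides of the inequality are multiplicative under covers. So if $X$ is closed and has a symplectic finite cover with $b^+>1$, then \textbf{Q2} has a positive answer, by Taubes' theorem \cite{Ta94} and the adjunction inequality \cite{KM94,MST96}. This makes \textbf{Q2} a basic test for \textbf{Q1}.

Baykur and Friedl \cite{BF} studied \textbf{Q1} for fibered $4$-manifolds by means of the virtual fibering of $3$-manifolds \cite{Ag13}; see also \cite{LN}. A four-dimensional counterpart of virtual fibering would be an answer to \textbf{Q1} for hyperbolic $4$-manifolds. In this direction Lin and Martelli \cite{LM} recently found symplectic manifolds which are hyperbolic orbifolds with cone angle $\pi$.

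For hyperbolic manifolds, even \textbf{Q2} contains a long-standing problem. Gromov, Lawson and Thurston \cite{GLT} and Kuiper \cite{Ku88} constructed complete hyperbolic metrics on non-trivial plane bundles over closed surfaces $\Sigma$. The conjecture of \cite{GLT} is that the Euler number of any such bundle satisfies $|e|\leq|\chi(\Sigma)|$. Examples with $|e|=\frac35|\chi(\Sigma)|$ are given in \cite{AC}. The best general bound we know of in the literature is Kapovich's $|e|\leq\exp\exp(10^8|\chi(\Sigma)|)$, see \cite{Ka93,AC}; bounds under extra hypotheses appear in \cite{Ho}. Negative curvature alone puts no restriction on $e$ \cite{An87}.

We answer \textbf{Q2} for all hyperbolic $4$-manifolds with the homotopy type of a surface.

\begin{thmA}
Let $X$ be a complete hyperbolic $4$-manifold whose fundamental group is that of a closed orientable surface. Then every closed surface $S\subset X$ satisfies $|S\cdot S|\leq\chi_-(S)$.
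\end{thmA}

The first item of the next theorem is the conjecture of \cite{GLT}.

\begin{thmB}
Let $\Sigma$ be a closed surface of genus $g\geq2$. Then $|e|\leq 2g-2$ in each of the following cases:
\begin{itemize}
\item[(1)] $e$ is the Euler number of a plane bundle over $\Sigma$ whose total space has a complete hyperbolic metric;
\item[(2)] $e$ is the self-intersection of a $\pi_1$-injective embedding of $\Sigma$ in a complete hyperbolic $4$-manifold;
\item[(3)] $e$ is the Euler number of a circle bundle over $\Sigma$ whose pull-back to the universal cover of $\Sigma$ is a domain in $S^3$ on which $\pi_1(\Sigma)$ acts by M\"obius transformations.
\end{itemize}
\end{thmB}

The proof has three steps, one in each of the first three sections. We first find one cusped hyperbolic manifold $N$ all of whose finite covers have symplectic fillings. We then perturb any convex hyperbolic manifold with free fundamental group into a cover of $N$, which gives an adjunction inequality with a boundary term. Finally we show that every discrete surface group has convex cocompact free subgroups for which the boundary term is negligible. Section~\ref{sec:proof} combines these steps.

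\begin{remark}
\textbf{(1)} The group $\pi_1(X)$ is only assumed to be discrete. It may contain parabolics, it may be geometrically infinite, and we assume nothing about its limit set. The third step is what makes this possible.

\noindent\textbf{(2)} That a manifold commensurable with $N$ is the complement of Lagrangian tori in a product of surfaces is due to Martelli \cite{Ma24}. Making such tori symplectic and branching along them follows \cite{Go95,Au00,LM}. The perturbation of free groups into lattices is Bowen's \cite{Bo09}; we need a weighted form of it. Polyhedral hulls and reflections go back to Scott \cite{Sc78}. Percolation by random hyperplanes is studied in \cite{MR}, and the periodic approximation in Section~\ref{sec:periodic} uses the weight method of \cite{Bo09,KN13}.

\noindent\textbf{(3)} We do not claim that the bound $2g-2$ is attained, and we do not answer \textbf{Q1}. Theorem~B~(2) says that $\pi_1$-injective surfaces never make a hyperbolic manifold fail the test \textbf{Q2}.
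\end{remark}

\noindent\textit{Conventions.} Manifolds, bundles and surfaces are smooth and oriented. Surfaces are embedded and may be disconnected. We write $G=\operatorname{Isom}^+(\HH^4)$ and fix a point $o\in\HH^4$. The convex hull of a set $A\subset\HH^4$ is $\Hull(A)$. The letter $c$ denotes positive constants which may change from line to line.

\section{A cusped manifold with symplectic fillings}\label{sec:N}

Let $P\subset\HH^4$ be the finite-volume right-angled polytope with ten facets, see \cite{RT00,PV05,Ma24}. Its facets are indexed by the two-element subsets of $\Z/5$, and two facets meet if and only if the subsets do. For each $i\in\Z/5$ there is a finite vertex, on the four facets containing $i$, and an ideal vertex, on the six facets not containing $i$. The link of an ideal vertex is a cube, whose opposite faces correspond to disjoint subsets.

Let $W$ be the reflection group of $P$, let $\Gamma<G$ be the kernel of its abelianization $W\to(\Z/2)^{10}$, and put $N=\Gamma\bs\HH^4$. We call the translates of $P$ \emph{chambers} and the mirrors of $W$ \emph{walls}. The reflection in a wall maps to one of the ten generators of $(\Z/2)^{10}$, which we call the \emph{type} of the wall. Walls that meet have different types.

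\begin{theorem}\label{thm:N}
Every finite cover $N'$ of $N$, with either orientation, is an open subset of a closed symplectic $4$-manifold with $b^+>1$. Consequently $|S\cdot S|\leq\chi_-(S)$ for every closed surface $S\subset N'$.
\end{theorem}

\begin{proof}
Put $a_i=\{i,i+1\}$ and $b_i=\{i+2,i+4\}$. Then $a_i$ meets $a_{i\pm1}$, $b_i$ meets $b_{i\pm2}$, and $a_i$ meets $b_j$ unless $i=j$. Let $D_1$ and $D_2$ be pentagons whose sides are labeled by the $a_i$ and the $b_i$ according to these adjacencies. The five squares $a_i\times b_i$ in $D_1\times D_2$ are pairwise disjoint.

Truncate $D_1\times D_2$ along these squares, and truncate $P$, in the Klein model, at its ideal vertices. The resulting simple polytopes have the same incidences of vertices and facets. Indeed, the cube coming from $a_i\times b_i$ corresponds to the ideal vertex $i+3$, and the five vertices not on any cube are $\{a_i,a_{i+1},b_{i+2},b_{i+4}\}$, which consists of the subsets containing $i+1$. Combinatorially equivalent simple polytopes are diffeomorphic as manifolds with corners \cite{Da14}. Hence
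\[P\cong(D_1\times D_2)\setminus\textstyle\bigcup_i a_i\times b_i.\]

Reflecting $D_j$ in its sides by $(\Z/2)^5$ gives a surface $\Sigma_j$ of genus $5$. The preimage of a side consists of four circles. They cut $\Sigma_j$ into two connected halves, each bounded by all four, so each circle is non-separating. Thus $N$ is the complement in $\Sigma_1\times\Sigma_2$ of finitely many disjoint tori, each a product of non-separating curves.

These tori are non-zero in real homology, and they are Lagrangian for a product symplectic form $\omega$, which can be chosen to induce either orientation. Choose a cohomology class that is non-zero on every torus. After adding exact forms supported near the tori, it is represented by a closed form $\alpha$ that restricts to an area form on each of them. For small $\varepsilon>0$ the form $\omega+\varepsilon\alpha$ is symplectic and the tori are symplectic submanifolds.

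Each torus has a neighborhood $T^2\times D^2$ with the form $\omega_{T^2}+r\,dr\wedge d\theta$. The corresponding ends of $N'$ are quotients of $\R^2\times\R\times(0,r_0)$ by finite index subgroups of $\Z^2\oplus2\pi\Z$. Suppose that such a subgroup meets the last factor in $2\pi k\Z$. In the polar coordinates $(\sqrt k\,r,\theta/k)$, the end is the quotient of $\R^2\times(\text{punctured disc})$, with a product form, by $\Z^2$ acting by translations on the first factor and rotations on the second. So the symplectic form extends over the center of the disc. We obtain a closed symplectic manifold $M\supset N'$. It maps to $\Sigma_1\times\Sigma_2$ with positive degree, whence $b^+(M)>1$.

By \cite{Ta94,KM94,MST96}, a connected surface of genus $g\geq1$ and non-negative square in $M$ has square at most $2g-2$. Adding a trivial handle shows that no sphere has positive square. Summing over components gives $S\cdot S\leq\chi_-(S)$, and the other orientation gives $-S\cdot S\leq\chi_-(S)$.
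\end{proof}

\section{Surfaces with boundary}\label{sec:relative}

By a \emph{convex manifold} we mean a compact quotient $V=F\bs C$. Here $C\subsetneq\HH^4$ is a closed convex domain whose boundary is smooth with positive definite second fundamental form, and $F<G$ is a discrete group acting freely on $C$.

Let $S\subset V$ be a compact properly embedded surface, and let $K=\partial S$ carry its arclength metric. For $L\geq1$, an \emph{$L$-framing} of $S$ is an embedding
\[\iota\colon K\times[-2,2]^2\to\partial V,\qquad\iota(x,0,0)=x,\]
such that $d\iota$ and its inverse have norm at most $L$. We also require that each component of $K$ have length at least $1/L$. Let $e(S,\iota)$ be the intersection number of $S$ with a push-off bounded by $\iota(K\times\{(0,1)\})$. The aim of this section is the following inequality, whose constant does not depend on $V$.

\begin{theorem}\label{thm:relative}
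For every $L$ there is a constant $c_L$ with the following property. If $V$ is a convex manifold with free fundamental group and $S\subset V$ has an $L$-framing $\iota$, then
\[|e(S,\iota)|\leq\chi_-(S)+c_L\length(\partial S).\]
\end{theorem}

Fix a $W$-invariant family of disjoint open horoballs at the ideal vertices of the chambers, so small that each meets only the walls through its center. Let $h(x)$ be the distance from $x$ to the complement of their union. The part of $N$ where $h\geq t$ has volume $O(e^{-3t})$, so the average $I$ of $e^{2h}$ over $N$ is finite.

\subsection{Subgroups of the lattice}

Let $C\subset\HH^4$ be closed and convex, with nearest point projection $\pr$. We need two elementary facts.

\begin{lemma}\label{lem:pr}
\begin{enumerate}
\item A geodesic arc which stays at distance at least $R$ from $C$ projects to a path of length less than $4/\sinh R$.
\item A hyperplane which meets the segment $[\pr q,q]$ and comes within $R$ of $C$ passes within $R+1$ of $\pr q$.
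\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that the arc $\gamma$ is compact. Let $\gamma(0)$ be its point closest to $C$. Comparison with the supporting hyperplane at $\pr\gamma(0)$ gives $\sinh d(\gamma(t),C)\geq\sinh R\cosh t$. At distance $d$ from $C$ the map $\pr$ contracts by at least $1/\cosh d$, and $\int_\R dt/\cosh t<4$.

(2) Let the hyperplane contain $q_1\in[\pr q,q]$ and a point $q_2$ within $R$ of some $x\in C$. The angle at $\pr q$ between $q_1$ and $x$ is at least $\pi/2$, so $[q_1,x]$ passes within $1$ of $\pr q$. This segment lies within $R$ of $[q_1,q_2]$.
\end{proof}

\begin{proposition}\label{prop:lattice}
For every $L$ there is a constant $c'_L$ such that, if $V=H\bs C$ is a convex manifold with $H<\Gamma$ and $S\subset V$ has an $L$-framing $\iota$, then
\[|e(S,\iota)|\leq\chi_-(S)+c'_L\int_{\partial S}e^{2h}.\]
\end{proposition}

\begin{proof}
In this proof constants depend only on $L$. Choose $R$ with $4/\sinh R<1/L$. Let $\widetilde Y$ be the intersection of all closed half-spaces that are bounded by walls and contain the $R$-neighborhood of $C$. It is a convex union of chambers. Its boundary is at distance at least $R$ from $C$, and every wall meeting its interior comes within $R$ of $C$. We call its facets \emph{faces}. Put $Y=H\bs\widetilde Y$.

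Let $x\in C$, and let $Q\subset\widetilde Y$ be a chamber containing a point $q$ with $d(\pr q,x)\leq1$. A wall separating $Q$ from a chamber containing $x$ meets $[x,\pr q]\cup[\pr q,q]$. By Lemma~\ref{lem:pr}~(2):
\begin{equation}\label{eq:walls}
\text{every such wall meets the ball $B(x,R+2)$.}
\end{equation}
In particular $Y$ consists of finitely many chambers. A normal ray from $\partial C$ either crosses $\partial\widetilde Y$ once, transversely, or converges to an ideal vertex of $\widetilde Y$. So $\pr$ identifies $\partial Y$ with the complement of a finite set in $\partial V$, and it is an immersion on every face.

\begin{claim1}
For $x\in C$, the projections of the edges of $\widetilde Y$ have total length at most $ce^{2h(x)}$ inside $B(x,1)$.
\end{claim1}

By Lemma~\ref{lem:pr}~(1), a single edge contributes less than $1$. If $h(x)\leq R+3$, then boundedly many walls meet $B(x,R+2)$. By \eqref{eq:walls}, boundedly many chambers are involved and the claim follows.

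Otherwise $B(x,R+2)$ lies in one of the horoballs. Use the upper half-space model in which this horoball is the region above height $1$. Then $x$ has height $y=e^{h(x)}$. The chambers with a vertex at $\infty$ are columns over the cubes of a fixed grid in $\R^3$. By \eqref{eq:walls}, the chambers involved are columns within Euclidean distance $cy$ of $x$, so there are at most $cy^3$ of them. Their non-vertical edges miss the horoball. A point of such an edge which projects into $B(x,1)$ is therefore at distance at least $h(x)-1$ from $C$. The points of a geodesic at that distance from $C$ form at most two arcs, so each of these edges contributes at most $c/y$. Finally, the columns in $\widetilde Y$ lie over a convex union of cubes, so $\widetilde Y$ has at most eight edges ending at $\infty$. The total is at most $cy^2$, which proves Claim~1.

\smallskip
For $|t|<1$ consider the union of annuli $E_t=\iota(K\times[-1,1]\times\{t\})$. Since $h$ is $1$-Lipschitz, the image of $\iota$ is covered by unit balls $B(x_j,1)$ with $\sum e^{2h(x_j)}\leq c\int_Ke^{2h}$. The coordinate $t$ is $L$-Lipschitz along paths in this image. By Claim~1 and averaging over $t$, we can choose $t$ so that $E_t$ meets the projected edges of $Y$ in at most $c\int_Ke^{2h}$ points. By Sard's theorem we may also assume that $E_t$ misses the projections of the finite and ideal vertices, and is transverse to those of the edges and $2$-faces. We now regard $E_t$ as a subset of $\partial Y$.

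Let $K_\pm\subset\partial E_t$ be the curves given by the endpoints $\pm1$. Any path in $\partial V$ from $K_+$ to $K_-$ has length at least $1/L$. By Lemma~\ref{lem:pr}~(1) and the choice of $R$, no face of $Y$ meets both $K_+$ and $K_-$. Let $J$ be the set of faces meeting $K_+$. Let $\Pi$ be the union of the $2$-faces which lie between a face in $J$ and a face not in $J$. Then $\Pi\cap E_t$ is a closed $1$-manifold separating $K_+$ from $K_-$. So it contains a core curve of each annulus. Let $K'$ be a union of such core curves, one for each annulus, and call its intersections with the edges of $Y$ \emph{corners}. The number $k$ of corners is at most $c\int_Ke^{2h}$. The proposition now follows from the next claim.

\begin{claim2}
We have $|e(S,\iota)|\leq\chi_-(S)+k/4$.
\end{claim2}

Isotope $S$ until its boundary is $\pr K'$, and extend it by normal segments to a piecewise smooth surface $S_Y\subset Y$ bounded by $K'$. Give each face of $Y$ one of twenty colors, recording its type and whether it belongs to $J$. Faces with a common point have different colors. Take copies $Y_w$ of $Y$ indexed by $w\in(\Z/2)^{20}$, and glue $Y_w$ to $Y_{w+e_i}$ along the faces of color $i$. The result is a complete hyperbolic manifold $\widehat Y$ made of finitely many chambers.

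Forgetting $J$ sends $w$ to an element $\bar w$ of the deck group $(\Z/2)^{10}$ of $N\to P$. The compositions of $Y_w=Y\to N$ with $\bar w$ fit together to a finite covering $\widehat Y\to N$. Call $w$ \emph{even} if it has an even number of non-zero entries, and orient $\widehat Y$ so that the even copies have the orientation of $Y$.

Let $\widehat S$ be the union of the copies of $S_Y$ in the $2^{19}$ even copies of $Y$. Orient the copy in $Y_w$ by the sign $(-1)^j$, where $j$ is the number of non-zero entries of $w$ at colors of $J$. Along an arc of $K'$ in the interior of a $2$-face, exactly two even copies meet. They lie in opposite quadrants and have opposite signs, so their orientations fit together.

Near a corner, $Y$ is $[0,\infty)^3\times\R$, with $K'$ arriving in $\{x_1=x_3=0\}$ and leaving in $\{x_2=x_3=0\}$. Four even copies meet there, in four different octants. The tangent cone of their union projects injectively to $\R^3$, onto the cone over a simple closed polygon. So $\widehat S$ is a closed oriented locally flat surface, and we can smooth it.

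Arcs of $K'$ are shared by two copies and corners by four. Hence a component of $S$ with $k_0$ corners contributes its Euler characteristic minus $k_0/4$ for each copy, and
\[\chi_-(\widehat S)\leq2^{19}\big(\chi_-(S)+k/4\big).\]
Repeating the construction with a nearby value of $t$ gives a surface homologous to $\widehat S$. It meets $\widehat S$ only in the interiors of the even copies, with intersection number $e(S,\iota)$ in each. So $\widehat S\cdot\widehat S=2^{19}e(S,\iota)$, and Claim~2 follows from Theorem~\ref{thm:N}.
\end{proof}

\subsection{Moving a free group into the lattice}

Let $Z=\Gamma\bs G$, with its right action of $G$ and invariant probability measure $\mu$. Put $h(\Gamma g)=h(go)$. Apart from the function $\phi$, the next lemma and its proof are Bowen's \cite{Bo09}.

\begin{lemma}\label{lem:bowen}
Let $F<G$ be a convex cocompact free group with basis $\mathcal B$. Let $U$ be a neighborhood of $1$ in $G$ and let $\phi\colon Z\to(0,\infty)$ be integrable. Then there are a finite set $\Xi$ with a transitive right action of $F$ and a map $\zeta\colon\Xi\to Z$ such that
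\[\zeta(\xi s)\in\zeta(\xi)Us\quad(\xi\in\Xi,\ s\in\mathcal B),\qquad\frac1{|\Xi|}\sum_{\xi}\phi(\zeta(\xi))\leq2\int\phi\,d\mu.\]
\end{lemma}

\begin{proof}
Choose $T>\max_{s\in\mathcal B}d(o,so)$. Partition the compact set $\{h\leq T\}\subset Z$ into Borel sets $Z_1,\dots,Z_m$ so small that $Z_j\subset zU$ for all $z\in Z_j$. Given $z=\Gamma g$, call an edge $(f,fs)$ of the Cayley tree of $F$ \emph{deep} if $h(zf)>T$. Let $\tau(z)$ be the subtree of vertices joined to $1$ by deep edges.

If $\tau(z)$ has an edge, then all points $gfo$ with $f\in\tau(z)$ lie in one horoball. So $\tau(z)$ is finite unless $g$ maps a limit point of $F$ to the center of a horoball. The limit set of $F$ has measure zero \cite{Tu84}, hence $\tau(z)$ is finite for almost every $z$.

Let $v(z)$ and $\bar\phi(z)$ be the averages over $f\in\tau(z)$ of
\[\big(1_{Z_j}(zf)-1_{Z_j}(zfs^{-1})\big)_{j,s}\qquad\text{and}\qquad\phi(zf).\]
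We have $\tau(zf)=f^{-1}\tau(z)$ for $f\in\tau(z)$, and $\mu$ is invariant, so this averaging preserves integrals. Thus $\int v=0$ and $\int\bar\phi=\int\phi$. The mean of an integrable function with values in a finite-dimensional space lies in the convex hull of its values. So there are finitely many points $z_i$ and weights $p_i>0$ with sum $1$ such that
\[\sum p_iv(z_i)=0,\qquad\sum p_i\bar\phi(z_i)<2\int\phi.\]
The vectors $v(z_i)$ are rational, so we may take the $p_i$ rational.

Take a number of copies of each tree $\tau(z_i)$ proportional to $p_i/|\tau(z_i)|$, and define $\zeta(f)=z_if$ on them. The missing outgoing $s$-edges are at the vertices with $\zeta\in\bigcup Z_j$, and the missing incoming ones are at the vertices with $\zeta s^{-1}\in\bigcup Z_j$. The first equation says that their numbers agree for each $j$ and $s$. Matching them gives a finite $F$-set with the required properties, except perhaps transitivity. Pass to an orbit on which the average of $\phi\circ\zeta$ is smallest.
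\end{proof}

\subsection{The proof of Theorem~\ref{thm:relative}}

Write $V=F\bs C$. If $K=\partial S$ is empty there is nothing to prove, since $H_2(V)=0$. Let $K_0\subset\partial C$ be a bounded fundamental domain for the preimage of $K$, and put
\[\phi(\Gamma g)=\int_{K_0}e^{2h(gx)}\,dx.\]
Then $\int\phi\,d\mu=I\cdot\length(K)$. Apply Lemma~\ref{lem:bowen} with a small $U$, and let $F'$ be the stabilizer of a point $\xi_0\in\Xi$. Its index is $n=|\Xi|$.

Write $\zeta(\xi s)=\zeta(\xi)u_{\xi,s}s$ with $u_{\xi,s}\in U$. Define $u\colon F\to G$ along the Cayley tree by choosing $u(1)\in\zeta(\xi_0)$ and setting $u(fs)=u(f)u_{\xi_0f,s}s$. Then $\Gamma u(f)=\zeta(\xi_0f)$. Moreover $u(f'f)=\rho(f')u(f)$ for $f'\in F'$, where $\rho(f')=u(f')u(1)^{-1}$ defines a homomorphism $F'\to\Gamma$.

Fix, independently of $U$, a smooth compactly supported function $\varphi\geq0$ with $\sum_f\varphi(f^{-1}x)=1$ near $C$. In the hyperboloid model, let $\Phi(x)$ be the normalization of
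\[\sum_{f\in F}\varphi(f^{-1}x)\,u(f)f^{-1}x.\]
This map is $\rho$-equivariant. On any fixed compact subset of $C$, the maps $u(f)^{-1}\circ\Phi\circ f$ converge smoothly to the identity as $U$ shrinks, uniformly in $f\in F$.

So for small $U$ the map $\Phi$ is a local diffeomorphism, and it pulls back the hyperbolic metric to an $F'$-invariant metric on $C$ for which $\partial C$ is still convex, with positive definite second fundamental form. The developing map of a complete simply connected hyperbolic manifold with convex boundary is an embedding onto a convex set \cite[Section~I.1.4]{CEG}. Hence $\Phi$ identifies the $n$-fold cover $F'\bs C$ of $V$ with a convex manifold $V'$ whose group $\rho(F')$ lies in $\Gamma$.

Let $S'\subset V'$ be the preimage of $S$. For small $U$ the lifted framing is a $2L$-framing, and
\[\int_{\partial S'}e^{2h}\leq2\sum_\xi\phi(\zeta(\xi))\leq4nI\length(K).\]
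Both $e$ and $\chi_-$ are multiplied by $n$ in the cover. Proposition~\ref{prop:lattice} gives the theorem with $c_L=4Ic'_{2L}$.\qed

\section{Convex F{\o}lner sets in surface groups}\label{sec:folner}

Let $\Lambda<G$ be a discrete group isomorphic to $\pi_1(\Sigma)$, where $\Sigma$ is a closed surface of genus at least two. We identify $\lambda\in\Lambda$ with the point $\lambda o\in\HH^4$. By discreteness, a ball of radius $t$ contains $O(e^{3t})$ points of $\Lambda$. In this section we prove the following theorem.

\begin{theorem}\label{thm:folner}
For all $r\geq2$ and $\eta>0$ there are a convex cocompact free subgroup $F<\Lambda$ and non-empty $F$-invariant sets $A\subset A^+\subset\Lambda$, with finitely many orbits, such that:
\begin{enumerate}
\item $|F\bs(A^+\setminus A)|\leq\eta\,|F\bs A|$;
\item if $\lambda\in\Lambda\setminus A^+$ and $d(\lambda,A^+)\leq r$, then $d(\lambda,\Hull A)\geq r-1$.
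\end{enumerate}
\end{theorem}

The obvious candidate for $A$ comes from a long piece of a cyclic cover of $\Sigma$. But its group need not be convex cocompact, and we have no control over the orbit points which its convex hull swallows. We deal with the second problem by cutting $\HH^4$ along sparse random hyperplanes, and with the first by cutting the surface along much sparser random arcs.

Fix a hyperbolic metric on $\Sigma$ and a generic point $o'\in\HH^2$. Write $\lambda'=\lambda o'$ and $|\lambda|=d(o',\lambda')$. Choose $D_0$ so that every point of $\HH^2$ is at distance less than $D_0$ from $\Lambda o'$.

\subsection{Random hyperplanes}

Call an element of $\Lambda$ loxodromic if it is loxodromic on $\HH^4$. Such elements exist since $\Lambda$ is non-elementary. Let $\gamma_1,\gamma_2$ be conjugates of one of them with different axes in $\HH^2$. By discreteness they have no common fixed point in $\partial\HH^4$, so $\gamma_1^j\gamma_2^j$ is loxodromic for large $j$. Its fixed points in $\partial\HH^2$ tend to the attracting point of $\gamma_1$ and the repelling point of $\gamma_2$. Hence the axes in $\HH^2$ of loxodromic elements are dense among all geodesics.

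By compactness, we can choose finitely many $\Lambda$-orbits of such axes so that every open geodesic segment of length $1$ crosses one of them transversely. We call these axes \emph{fences}. A fence $\ell$ has a corresponding axis $\hat\ell\subset\HH^4$. By discreteness:
\begin{itemize}
\item[(i)] a ball in $\HH^4$ meets $\hat\ell$ for a number of fences bounded in terms of its radius;
\item[(ii)] there is $r_1$ such that $d(\lambda_1,\hat\ell)\leq r_1$ whenever $d(\lambda_1,\lambda_2)\leq r$ and $\ell$ separates $\lambda_1'$ from $\lambda_2'$.
\end{itemize}

Take a Poisson process of hyperplanes in $\HH^4$ whose intensity is $p$ times the invariant measure. We call the complementary components \emph{cells}. Let $m$ be the number of cells meeting the ball $B=B(o,r)$. If $j$ hyperplanes meet $B$ then $m\leq2^j$, so $\E m\leq e^{cp}$. We fix $p>0$ so small that
\[\E m\leq1+\eta/4.\]
A fence $\ell$ is \emph{blocked} for a cell $\Theta$ if $d(\hat\ell,\Theta)>r+r_1$. The fences blocked for $\Theta$ cut $\HH^2$ into convex sets, the \emph{regions} of $\Theta$. For $\lambda\in\Lambda$, let $m_\lambda$ be the number of cells meeting $B$ whose region containing $o'$ meets $B(\lambda',D_0)$.

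\begin{lemma}\label{lem:decay}
There is a constant $c$ such that $\E m_\lambda\leq c\,e^{-|\lambda|/c}$ for all $\lambda$.
\end{lemma}

\begin{proof}
At least $|\lambda|-c$ fences $\ell$ separate $o'$ from $B(\lambda',D_0)$ and satisfy $d(o,\hat\ell)>2r+r_1+4$. For such a fence, consider the perpendicular from $o$ to $\hat\ell$, and the two hyperplanes orthogonal to it at distances $r+r_1+1$ and $r+r_1+3$ from $\hat\ell$. Let $\mathcal H_\ell$ be the set of hyperplanes separating these two. Its measure is positive and independent of $\ell$. Its members miss $B$, and if one of them belongs to the process, then $\ell$ is blocked for every cell meeting $B$, so $m_\lambda=0$.

A member of $\mathcal H_\ell$ crosses the perpendicular at an angle bounded from below. So its point nearest to $o$ lies within a bounded distance of $\hat\ell$. By (i), a hyperplane belongs to boundedly many of the sets $\mathcal H_\ell$, and their union has measure at least $|\lambda|/c-c$. The probability that the process misses this union is at most $ce^{-|\lambda|/c}$. This event is independent of $m$, and $m_\lambda\leq m$.
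\end{proof}

\subsection{Random cuts of the surface}

Choose a non-separating simple closed geodesic on $\Sigma$. Let $\Lambda_n<\Lambda$ be the group of the $n$-fold cyclic cover dual to it. Cut this cover along one of the $n$ lifts of the geodesic. The resulting surface has free fundamental group $F_n$, and we cut it further into a disc along disjoint geodesic arcs.

We call the lifts to $\HH^2$ of these cuts \emph{lines} and \emph{arcs}, respectively. We may assume that they miss $\Lambda o'$. They divide $\HH^2$ into compact convex \emph{tiles}, which $\Lambda_n$ permutes simply transitively. Label the tiles by $\Lambda_n$. The arcs are then the edges of a forest with vertex set $\Lambda_n$, whose components are translates of the Cayley tree of $F_n$.

\begin{lemma}\label{lem:cuts}
For every $q\in(0,1)$ there are $\kappa,j_0>0$ and a $\Lambda_n$-invariant random set of \emph{closed} edges with the following properties. Each edge is closed with probability at most $2q$. The endpoints of any reduced path of $j\geq j_0$ edges, none of them closed, are at distance at least $\kappa j$ in $\HH^4$.
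\end{lemma}

\begin{proof}
First close each edge independently with probability $q$. Put $\kappa=q/6$, and call a reduced path of $j\geq j_0$ edges \emph{bad} if its endpoints are at distance less than $\kappa j$. Now close the two end edges of each bad path which had no closed edge after the first step. A path is determined by its endpoints, so a given edge is an end edge of at most $ce^{3\kappa j}$ bad paths of length $j$. The probability that it is closed in the second step is at most $\sum_{j\geq j_0}ce^{3\kappa j}e^{-qj}$, which is less than $q$ for large $j_0$.
\end{proof}

We take these closed edges independent of the hyperplanes. The lines and the closed arcs divide $\HH^2$ into convex sets, which we call \emph{pieces}.

\subsection{Random F{\o}lner sets}

A \emph{class} is a non-empty set of the form
\[A=\{\lambda\in\Lambda\;|\;\lambda\in\Theta,\ \lambda'\in\Theta_1\cap\Theta_2\},\]
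where $\Theta$ is a cell, $\Theta_1$ is a region of $\Theta$, and $\Theta_2$ is a piece. Almost surely the classes partition $\Lambda$. For a class $A$, let $A^+$ be the set of points that can be joined to $A$ by a chain in $\Lambda$ which has steps of length at most $r$ and stays at distance less than $r$ from $\Hull A$. By construction,
\begin{equation}\label{eq:exposed}
\lambda\notin A^+\text{ and }d(\lambda,A^+)\leq r\quad\Longrightarrow\quad d(\lambda,\Hull A)\geq r.
\end{equation}

\begin{lemma}\label{lem:small}
For large $n$, and then small $q$, we have
\[\frac1n\sum_{\lambda\in\Lambda_n\bs\Lambda}\E\,\#\{\text{classes }A\;|\;\lambda\in A^+\setminus A\}\leq\eta/2.\]
\end{lemma}

\begin{proof}
Translate the lines and arcs by a uniformly random coset of $\Lambda_n$. The left side then becomes the expected number of classes with $1\in A^+\setminus A$. After this translation, the expected number of lines and closed arcs meeting any given ball of radius $D_0+1$ is at most $\theta=c/n+c(n)q$. We can make $\theta$ as small as we like. No other constant in this proof depends on $n$ or $q$.

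Suppose that $1\in A^+\setminus A$. The cell of $A$ contains $\Hull A$, so it meets $B$. By (ii), a chain from $A$ to $1$ as above crosses no blocked fence, so the region of $A$ is the one containing $o'$. Thus $A$ is determined by its cell and its piece. At most $m-1$ such classes have the piece containing $o'$, because the class of $1$ is excluded. They contribute at most $\eta/4$ to the expectation.

It remains to count the classes whose piece does not contain $o'$. The convex hull of a set in $\HH^4$ lies within a universal distance of the segments joining its points. So there are $a,b\in A$ with $d(o,[a,b])\leq c$. The segment $[a',b']\subset\HH^2$ lies in both the region and the piece of $A$. Choose $\lambda_0=a,\lambda_1,\dots,\lambda_k=b$ such that the $\lambda_i'$ lie within $D_0$ of points following this segment at unit steps, the last step possibly being shorter.

Consecutive $\lambda_i$ are a bounded distance apart in $\HH^4$. Either one of them is within a bounded distance of $o$, or the angle between $a$ and $b$ at $o$ is bounded from below and the $i$-th step subtends an angle of at most $ce^{-d(o,\lambda_i)}$. In both cases $\sum_ie^{-d(o,\lambda_i)}\geq1/c$. On the other hand $\sum_i(1+|\lambda_i|)^{-2}\leq c$, since the $\lambda_i'$ follow a geodesic. Hence some $\lambda_i$ belongs to the deterministic set
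\[\mathcal E=\{\lambda\in\Lambda\;|\;d(o,\lambda)\leq2\log(1+|\lambda|)+c\}.\]
This set has only $O((1+t)^6)$ elements with $|\lambda|\leq t$.

Let $k_\lambda$ be the number of pieces which meet $B(\lambda',D_0)$ and do not contain $o'$. We have shown that the remaining classes number at most $\sum_{\lambda\in\mathcal E}m_\lambda k_\lambda$. Lines and arcs do not cross, so $k_\lambda$ is at most the number of lines and closed arcs meeting the convex hull of $o'$ and $B(\lambda',D_0)$. Therefore $\E k_\lambda\leq c(1+|\lambda|)\theta$. By independence and Lemma~\ref{lem:decay}, the expected number of remaining classes is at most
\[c\,\theta\sum_{\lambda\in\mathcal E}(1+|\lambda|)e^{-|\lambda|/c}.\]
The series converges, so this is less than $\eta/4$ for small $\theta$.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:folner}}\label{sec:periodic}

Fix $n$ and $q$ as in Lemma~\ref{lem:small}, with the lines and arcs in their original position. It remains to replace the random classes by a periodic one.

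For a class $A$, let $\tau(A)$ be the smallest subtree of the forest containing the tiles of the points $\lambda'$, $\lambda\in A$. It has no closed edges. By Lemma~\ref{lem:cuts} it is quasi-isometrically embedded in $\HH^4$, with constants independent of $A$. By the Morse lemma there is a uniform $r_2$ such that $\tau(A)$ lies within $r_2$ of $\Hull A$, and $A^+$ lies within $r_2$ of $\tau(A)$.

Attach each $\lambda\in A$ to the vertex labeling the tile of $\lambda'$. Enumerate $\Lambda$ in order of distance from $o$, and attach each $\lambda\in A^+\setminus A$ to the vertex $f\in\tau(A)$ for which $f^{-1}\lambda$ comes first. The \emph{decoration} of a vertex $f$ records its edges in $\tau(A)$, together with the $f^{-1}$-translates of the two sets of points attached to it. There are finitely many possible decorations. Fix a large integer $M$. The \emph{pattern} at $f$ is the decorated ball of radius $M$ about $f$ in $\tau(A)$, translated by $f^{-1}$.

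For a pattern $\mathsf p$, let $w(\mathsf p)$ be the expected number of classes $A$ such that $1\in\tau(A)$ and the pattern at $1$ is $\mathsf p$. This is finite. Indeed, the cell of such a class comes within $r_2$ of $o$, its piece contains the tile $1$, and its region, being convex, meets that tile.

Let $\alpha(\mathsf p)$ and $\alpha^+(\mathsf p)$ be the numbers of points of $A$ and of $A^+\setminus A$ attached to the center of $\mathsf p$. By $\Lambda_n$-invariance and Lemma~\ref{lem:small},
\[\sum w(\mathsf p)\alpha(\mathsf p)=n,\qquad\sum w(\mathsf p)\alpha^+(\mathsf p)\leq\eta n/2.\]
For a basis element $s$ of $F_n$, an $s$-edge has a \emph{label}, namely the decorated union of the balls of radius $M-1$ about its endpoints, up to translation. The label can be read off from the pattern at either endpoint. By invariance, for each label, the patterns having an outgoing edge with this label at their center have the same total weight as those having an incoming one.

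These are finitely many linear equations with integer coefficients. So they have a solution $w'$ in non-negative integers, with the same support as $w$, such that $\sum w'\alpha^+\leq\eta\sum w'\alpha$. Take $w'(\mathsf p)$ vertices for each pattern $\mathsf p$, and match outgoing with incoming edges of the same label. In some component of the resulting finite graph we have $\sum\alpha>0$ and $\sum\alpha^+\leq\eta\sum\alpha$.

The universal cover of this component is a decorated subtree $\tau_0$ of the Cayley tree of $F_n$. Its deck group is a finitely generated subgroup $F<F_n$ acting cocompactly on $\tau_0$. By induction along paths, the decorated ball of radius $M$ about any vertex of $\tau_0$ is the pattern assigned to that vertex. Let $A_0$ be the set of attached points of the first kind, and $A_0^+$ the set of all attached points. Points of the first kind lie in the tiles they are attached to, so none is counted twice. Hence $(A_0,A_0^+)$ satisfies condition (1).

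Paths of length at most $M$ in $\tau_0$ are quasi-geodesics in $\HH^4$ with constants independent of $M$. By the local-to-global principle \cite[Chapter~3]{CDP}, for large $M$ the tree $\tau_0$ is quasi-isometrically embedded, again with constants independent of $M$. In particular $F$ is convex cocompact.

Finally we check (2). Let $\lambda\notin A_0^+$ be within $r$ of a point of $A_0^+$ attached to $f\in\tau_0$. Choose a translate $A$ of a class such that $\tau(A)$ and $\tau_0$ have the same decorated ball of radius $M$ about $f$. Then $d(\lambda,A^+)\leq r$. If $\lambda$ were in $A^+$, it would be attached to a vertex at bounded distance from $f$ in $\tau(A)$, and so would lie in $A_0^+$ for large $M$. Thus \eqref{eq:exposed} gives $d(\lambda,\Hull A)\geq r$.

Now use the Klein model centered at $\lambda$. A point of $A_0$ which is not in $A$ is attached to a vertex of $\tau_0$ lying beyond some vertex $f_1$ at tree distance $M$ from $f$. The vertex $f_1$ belongs to $\tau(A)$, so it is within $r_2$ of $\Hull A$. Since paths in $\tau_0$ are uniform quasi-geodesics, our point is within Euclidean distance $\varepsilon(M)$ of $\Hull A$, where $\varepsilon(M)\to0$ uniformly as $M\to\infty$. So $\Hull A_0$ lies in the Euclidean $\varepsilon(M)$-neighborhood of $\Hull A$. For large $M$ this gives $d(\lambda,\Hull A_0)\geq r-1$.\qed

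\section{Closed surfaces}\label{sec:proof}

\subsection{The proof of Theorem~A}

Write $X=\Lambda\bs\HH^4$. If $\Lambda$ is trivial or $\Z^2$, then it preserves the horospheres about some point. In that case $X$ is the product of a $3$-manifold and $\R$, and all intersection numbers vanish. So assume that $\Lambda$ has genus at least two. Since $X$ is aspherical, we may also assume that $S$ is connected and not a sphere.

Let $\widetilde S\subset\HH^4$ be the preimage of $S$, and let $\Delta\subset\widetilde S$ be a Borel fundamental domain contained in a ball $B(o,D)$. Fix a normal vector field $\nu$ on $S$ with finitely many zeros. Apply Theorem~\ref{thm:folner} with $r=2D+10$ and a small $\eta$, and put $a=|F\bs A|$. No constant below depends on $\eta$.

Let $C_0$ be the closed $D$-neighborhood of $\Hull A$, and let $C_t$ be the closed $t$-neighborhood of $C_0$. Put
\[S^*=C_4\cap\bigcup_{\lambda\in A^+}\lambda\Delta.\]
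Suppose that $x\in\lambda\Delta\cap C_4$ is within distance $1$ of $S^*$. Then $d(\lambda,A^+)\leq2D+1$ and $d(\lambda,\Hull A)\leq2D+4$, so $\lambda\in A^+$ by condition (2). Hence $S^*$ is open and closed in $\widetilde S\cap C_4$. It is $F$-cocompact, and $\lambda\Delta\subset S^*\cap C_0$ for $\lambda\in A$.

We now cut $S^*$ off by a convex function which has only finitely many local models. Fix a smooth function $\beta$ that vanishes on $(-\infty,0]$, has $\beta',\beta''>0$ on $(0,\infty)$, and satisfies $\beta(1/2)\geq1$. For an open half-space $U$, let $u$ be the hyperbolic sine of the signed distance to $\partial U$, positive on $U$, and put $\psi_U=\beta\circ u$. The Hessian of $u$ is $u$ times the metric. So $\psi_U$ is convex, with positive definite Hessian on $U$.

For a unit vector $v$ at $y\in\HH^4$, let $U_v$ be the half-space containing $y$ whose boundary is orthogonal to the geodesic of $v$, one unit behind $y$. Fix a locally finite $\Lambda$-invariant set $\mathcal N$ of unit vectors based on $\widetilde S$ which is $\varepsilon_0$-dense among all such vectors. Select those $v\in\mathcal N$ that are within $\varepsilon_0$ of the outward normal of $C_3$ at some point $x\in S^*\cap\partial C_3$. If the universal constant $\varepsilon_0$ is small enough, then $U_v$ contains $B(x,1/2)$ and is at distance at least $1$ from the supporting half-space of $C_0$ at the projection of $x$. It follows that $U_v\cap C_t$ lies within a distance of $x$ that is bounded in terms of $t$.

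Let $\psi_1$ be the sum of the $\psi_{U_v}$ over the selected $v$. The sum is locally finite and $F$-invariant. It vanishes on $C_0$ and is at least $1$ on $S^*\cap\partial C_3$. On the unit ball about a point of $S^*$, only vectors at bounded distance contribute. So on each such ball $\psi_1$ agrees with a $\Lambda$-translate of one of finitely many functions, and this list does not depend on $\eta$.

There are countably many finite sums of functions $\psi_{U_v}$ with $v\in\mathcal N$. Fix $\sigma\in(0,1)$ which is a regular value of all their restrictions to $\widetilde S$, and which none of them takes at a zero of the lift of $\nu$.

Let $\Omega_F$ be the domain of discontinuity of $F$. The group $F$ acts properly and cocompactly on $\HH^4\cup\Omega_F$, and $C_5$ accumulates only at its limit set. So there are finitely many half-spaces, with closures disjoint from the closure of $C_5$, whose $F$-translates cover $\Omega_F$ at infinity. Let $\psi_2$ be the sum of $\psi_U$ over these translates. Then
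\[V=F\bs\{\psi_1+\psi_2\leq\sigma\}\]
is a convex manifold with free fundamental group, and
\[S_V=F\bs\{x\in S^*\cap C_3\;|\;\psi_1(x)\leq\sigma\}\]
is a compact properly embedded surface in $V$.

The surface $S_V$ contains the $a$ orbits of the sets $\lambda\Delta$ with $\lambda\in A$. The rest of it, including its boundary, lies in at most $\eta a$ further orbits. Along $\partial S_V$ the normal bundle of $S_V$ is identified with the normal bundle of $\partial S_V$ in $\partial V$, and $\nu$ frames it. Since there are finitely many local models, the exponential map of $\partial V$ turns this framing into an $L$-framing $\iota$, with $L$ independent of $\eta$. For the same reason, the length, the total absolute geodesic curvature and the number of components of $\partial S_V$ are all $O(\eta a)$.

Counting the zeros of $\nu$ and applying the Gauss--Bonnet theorem, we get
\[e(S_V,\iota)=a\,(S\cdot S)+O(\eta a),\qquad\chi(S_V)=a\,\chi(S)+O(\eta a).\]
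No component of $S_V$ is a sphere, since a closed component covers $S$, and $O(\eta a)$ components are discs. Thus $\chi_-(S_V)\leq a\,\chi_-(S)+O(\eta a)$. Theorem~\ref{thm:relative} now gives
\[a\,|S\cdot S|\leq a\,\chi_-(S)+O(\eta a).\]
Divide by $a$ and let $\eta\to0$.\qed

\subsection{The proof of Theorem~B}

For (1), apply Theorem~A to the zero section. For (2), lift $\Sigma$ to the cover with fundamental group $\pi_1(\Sigma)$. The lift is embedded and has the same normal bundle.

For (3), let $\Omega\cong\HH^2\times S^1$ be the domain and $\Lambda\cong\pi_1(\Sigma)$ the group. Then $\Lambda$ is discrete, and the circle bundle is the boundary of the manifold $\Lambda\bs(\HH^4\cup\Omega)$. Let $\gamma\subset\Omega$ be a fiber. Suitable translates $\lambda\gamma$ converge to a point outside $\Omega$, so $\gamma\cup\lambda\gamma$ is a split link for some $\lambda$. This link bounds an annulus of fibers. Hence $\gamma$ is unknotted and the nearby fibers give its zero framing. It follows that $\gamma$ bounds a disc in $\HH^4\cup\Omega$ whose parallel copies are disjoint and bounded by nearby fibers. Since $\Lambda$ is residually finite, this disc embeds in a cover of some finite degree $n$.

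The boundary of this cover is a circle bundle with Euler number $ne$. It has a section over the complement of $|ne|$ points near the base point of $\gamma$, whose indices at these points are all $+1$ or all $-1$. The closure of the section is a surface bounded by $|ne|$ fibers, and its framing differs from the zero framing by the same $\pm1$ on each. Cap it off with parallel discs and push it into the interior. We obtain a closed surface with Euler characteristic $n(2-2g)$ and self-intersection $\pm ne$, to which Theorem~A applies.\qed

\medskip
The perturbation in Lemma~\ref{lem:bowen} needs a free group, and this is why our argument does not reach surfaces which carry the whole fundamental group of a closed manifold. So the following case of \textbf{Q2} is left open.

\begin{question}
Does $|S\cdot S|\leq\chi_-(S)$ hold for every closed surface $S$ in every closed hyperbolic $4$-manifold?
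\end{question}

\end{document}
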